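\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\MI}{\mathbf{I}}
\newcommand{\KL}[2]{\mathrm{KL}(#1\,\|\,#2)}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Rcc}{\mathbf{R}^{\mathrm{cc}}}
\newcommand{\Rdt}{\mathbf{R}^{\mathrm{dt}}}
\newcommand{\nR}{\mathrm{noisyR}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\ab}{\mathrm{abort}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cF}{\mathcal{F}}

\title{Composition and Lifting for Randomized Communication\\ with Arbitrary Gadgets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a composition theorem for two-player randomized communication in which both the outer and the inner function are arbitrary. Let $f$ be a relation on $n$ bits, and let $g$ be a Boolean function with information complexity $I$. We show that solving $f\circ g^n$ takes $\Omega(\nR(f)\cdot I)-O(n\log(nI))$ bits, where $\nR$ is the noisy query complexity of Ben-David and Blais. We also prove a lifting theorem with no additive loss for every gadget with $I\geq c\log n$. It turns a $C$-bit protocol for $f\circ g^n$ into an algorithm for $f$ that makes $O(C/I)$ queries once it is given a very noisy copy of its input.

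These are two forms of the information lifting conjecture of~\cite{CFKMP21}. Previous bounds required a special $f$, as in XOR lemmas, or a special $g$, or had the total influence of $f$ in place of its query complexity.
\end{abstract}

\tableofcontents

\section{Introduction}

A composition theorem compares the complexity of a function $g$ with that of
\[
  f\circ g^n(x,y)=f\bigl(g(x_1,y_1),\ldots,g(x_n,y_n)\bigr),
\]
where an \emph{outer} function $f$ combines $n$ copies of the \emph{gadget} $g$. In two-player communication, Alice holds all the $x_i$ and Bob holds all the $y_i$. The obvious protocol runs a decision tree for $f$ and solves the $i$-th copy of $g$ when the tree asks for the $i$-th bit. Its cost is roughly the query complexity of $f$ times the cost of $g$. One would like to know that processing the copies jointly cannot do much better.

Two lines of work prove such statements by restricting one of the functions. Direct sum theorems and XOR lemmas~\cite{BBCR13,Yu22,IR24} allow any $g$, but $f$ is the identity or the parity. They embed one instance of $g$ in one coordinate and read its value from the output, so they need $f$ to be sensitive to single bits. Randomized lifting theorems~\cite{GPW20,CFKMP21,MM24} allow any $f$, but $g$ must have very small discrepancy. They rely on large rectangles being unbiased, which is false for many hard functions. Chattopadhyay, Filmus, Koroth, Meir and Pitassi~\cite{CFKMP21} conjectured a common generalization: if the information complexity of a total function $g$ satisfies $\IC(g)\geq c\log n$, then
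\begin{equation}\label{eqn_conj}
  \Rcc(f\circ g^n)=\Omega\bigl(\Rdt(f)\cdot \IC(g)\bigr)
\end{equation}
for every relation $f$. Here $\Rcc$ and $\Rdt$ are the randomized communication and query complexities.

In this paper, we prove two forms of~\eqref{eqn_conj}, for all relations $f$ on $n\geq2$ bits and all total or partial gadgets $g$. The first uses \emph{noisy queries}~\cite{BB20a}. A query of bias $\gamma\in[0,1]$ to a bit $z_i\in\{\pm1\}$ returns a random bit with mean $\gamma z_i$, and costs $\gamma^2$. Let $\nR(f)$ be the least expected cost of solving $f$ with such queries.

\begin{theorem}\label{thm_comp}
For every $f$ and every $g$ with $I=\IC(g)\geq 2$,
\[
  \Rcc(f\circ g^n)\geq \Omega\bigl(\nR(f)\cdot I\bigr)-O\bigl(n\log(nI)\bigr).
\]
\end{theorem}

Pednekar and Podder~\cite[Theorem 15]{PP26} proved that $\Rdt(f)=O(\nR(f)\log n)$ for every non-constant partial Boolean function $f$. For such $f$, Theorem~\ref{thm_comp} therefore gives
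\[
  \Rcc(f\circ g^n)\geq \Omega\bigl(\Rdt(f)\cdot I/\log n\bigr)-O\bigl(n\log(nI)\bigr).
\]
Up to the additive term and logarithmic factors, this matches the obvious protocol whenever $\IC(g)=\Theta(\Rcc(g))$. We use~\cite{PP26} nowhere else.

The second form has the hypothesis of the conjecture, ordinary queries, and no additive loss. A \emph{$\gamma$-hint} for $z\in\{\pm1\}^n$ is a string $W$ of independent bits with $\E W_i=\gamma z_i$. Let $\Rdt_\gamma(f)$ be the query complexity of $f$ when one $\gamma$-hint is given for free.

\begin{theorem}\label{thm_lift}
For every constant $\gamma\in(0,1)$ there is a constant $c$ such that, for every $f$ and every $g$ with $\IC(g)\geq c\log n$,
\[
  \Rcc(f\circ g^n)=\Omega\bigl(\Rdt_\gamma(f)\cdot\IC(g)\bigr).
\]
\end{theorem}

The hint is often of no use, and then we obtain~\eqref{eqn_conj} itself. Let $g^{\oplus t}$ be the XOR of $t$ copies of $g$.

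\begin{corollary}\label{cor}
The following hold for a sufficiently large constant $c$, which in (a) may depend on the implied constant.
\begin{enumerate}[(a)]
\item If $\Rdt(f)=\Omega(n)$ and $\IC(g)\geq c\log n$, then $\Rcc(f\circ g^n)=\Omega(n\cdot\IC(g))$.
\item If $f$ is Boolean with sensitivity $s$ and $\IC(g)\geq c\log n$, then $\Rcc(f\circ g^n)=\Omega(s\cdot\IC(g))$.
\item If $\Rdt(f)\geq1$, $t\geq 2\log n$ and $\IC(g)\geq c\log(nt)$, then
\[
  \Rcc\bigl(f\circ (g^{\oplus t})^n\bigr)=\Omega\bigl(\Rdt(f)\cdot t\cdot \IC(g)\bigr).
\]
\end{enumerate}
\end{corollary}

Part (a) extends the XOR lemma to every outer relation of linear query complexity. Part (c) says that the XOR of logarithmically many copies of \emph{any} such $g$ is a lifting gadget. See Appendix~\ref{app_cor} for the proofs.

Once partial gadgets are allowed, $\Rdt(f)$ cannot replace the query measure in either theorem. The example is that of~\cite{GLSS19}. Let $f$ ask for $w\in\{\pm1\}^n$ with $\langle w,z\rangle\geq10\sqrt n$, so that $\Rdt(f)=\Theta(\sqrt n)$. Let $g$ be Gap-Hamming on $m\geq n$ bits, so that $\IC(g)=\Omega(m)$~\cite{KLLRX15}. Sampling $O(m/n)$ positions in each copy predicts its value with bias $20/\sqrt n$. This solves $f\circ g^n$ with $O(m)$ bits, while~\eqref{eqn_conj} would give $\Omega(m\sqrt n)$.

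\bigskip

Both theorems come from the following \emph{simulation theorem}. Given distributions $\mu_+,\mu_-$ on the inputs of $g$, write $\mu_z=\mu_{z_1}\times\cdots\times\mu_{z_n}$. \emph{Bob's view} consists of his input and the transcript.

\begin{theorem}\label{thm_sim}
There is a constant $c$ such that every $g$ with $I=\IC(g)\geq c$ has distributions $\mu_\pm$ on $g^{-1}(\pm1)$ with the following property. Let $K\geq9$ be odd, let $C\geq2$, and suppose that $I\geq cK^2\log(nCK)$. For every $C$-bit protocol $\pi$ on $\cX^n\times\cY^n$, there is a noisy query algorithm that, given a $(1/K)$-hint for any $z$, samples Bob's view in $\pi$ under $\mu_z$ \emph{exactly}. With $J=\IC_{\mu_z}(\pi)+1\leq C+1$, its expected cost on $z$ is $O(J/I)$, and its expected number of queries is $O(K^2J/I)$.
\end{theorem}

Since the simulation is exact, Theorems~\ref{thm_comp} and~\ref{thm_lift} hold for every error probability for $f$, the same on both sides.

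We do not prove~\eqref{eqn_conj} in its original form. In particular, we do not know whether the hint and the additive term can be removed for all Boolean $f$ at the price of logarithmic factors. We also bound only the expected number of queries, so we do not obtain the exponentially small advantage of~\cite{Yu22,IR24}.

\subsection{Related work}

Barak, Braverman, Chen and Rao~\cite{BBCR13} proved a direct sum theorem and an XOR lemma for information. Yu~\cite{Yu22} recast their argument as a decomposition that removes one coordinate at a time, and used it to prove a strong XOR lemma for bounded rounds. This decomposition is our starting point. Further XOR lemmas appear in~\cite{IR24,SY25,She26}, and Sawettamalya and Yu~\cite{SY26} treat gap-majority.

The closest result to ours is due to Sawettamalya~\cite{Saw26}. It gives $\Rcc(f\circ g^n)\geq\Omega(\mathrm{Inf}(f)\cdot\IC_\mu(g)-n)$ for every total $f$ and every $\mu$ that makes $g$ unbiased, where $\mathrm{Inf}$ is the total influence. That paper also treats symmetric $f$, and asks for a general bound in terms of query complexity. The influence is at most the sensitivity, and it can be exponentially smaller than $\nR(f)$. The bounds in~\cite{SY26,Saw26} do have smaller additive terms than Theorem~\ref{thm_comp}.

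G\"o\"os, Pitassi and Watson~\cite{GPW20} proved the first randomized lifting theorem, for the index gadget. It was extended to low-discrepancy gadgets in~\cite{CFKMP21,MM24}. These proofs maintain rectangles of high min-entropy, which ours does not use. Anshu, Ben-David and Kundu~\cite{ABK21} used information cost to lift the classical adversary bound with a particular gadget. Iyer~\cite{Iye25} lifted sensitivity with arbitrary gadgets in the deterministic model.

In the query model, Ben-David and Blais~\cite{BB20a} showed that $\nR(f)$ is the best factor in a composition theorem for all inner functions. We borrow several tools. Simulating a process online with few queries to a hidden bit comes from~\cite{BB20a,BBGM22}. A minimax argument with a scoring rule comes from~\cite{BB20b}. The information odometer is due to Braverman and Weinstein~\cite{BW15}, and was applied to one-sided information cost in~\cite{GJPW18}. We prove the versions that we need.

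\section{Technical Overview}

\subsection{Replacing a coordinate by queries}

Fix $z$ and sample the inputs from $\mu_z$, where $\mu_+$ and $\mu_-$ have the same marginal on Bob's side. The decomposition in~\cite{BBCR13,Yu22} makes $Y_n$ public and lets Alice sample $X_n$ privately. The information cost then splits between a protocol for the first $n-1$ coordinates and a protocol $\tau_n$ for the last one.

A query algorithm cannot sample $X_n$ without knowing $z_n$. However, Alice needs only her \emph{messages}. Given $X_{<n}$ and $Y_n$, she has two possible strategies $A_+$ and $A_-$, one for each value of $z_n$. She can follow their common part and query $z_n$ only when it runs out. The probability of a query is then Bob's advantage for guessing $z_n$ in $\tau_n$. If $g$ is hard, a large advantage means that $\tau_n$ used up much of the information cost.

\subsection{Making the queries public}

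To remove the next coordinate, we must simulate Alice together with her queries. Their times may depend on $X_{<n}$, and so may reveal something about $z_{<n}$. We therefore write the queries and their answers into the transcript, and treat the result as a new protocol.

This raises the information cost by $O(\log(nC))$ per query. If each query is paid for by $\Omega(I)$ bits of information, the total number $q$ of queries satisfies
\[
  qI\lesssim C+q\log(nC).
\]
The last term is absorbed when $I\gg\log(nC)$. After $n$ steps all of Bob's input is public and Alice's input is gone. What remains is a query algorithm.

\subsection{Weak information and the hint}

In general, an advantage of $\varepsilon$ may cost only $\varepsilon^2I$ bits of information, so exact queries are too expensive. Instead, Alice tracks the posterior mean of $z_n$ by a random walk on a grid of spacing $2/K$, driven by noisy queries. The expected number of steps is proportional to the \emph{squared} advantage. The hint places the walk at $\pm1/K$, and no step is needed while the posterior mean stays between these two points.

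\subsection{The hard distribution}

The chain rule bounds the information cost of $\tau_n$ only under the true value of $z_n$. We thus need a pair $\mu_\pm$ for which a low cost under \emph{either one} of them implies a small advantage. An odometer turns information cost into the probability of a public event. A minimax argument then gives a pair that is hard in terms of this probability. Finally, if the event is rare under one distribution and the two are hard to tell apart, it is rare under both.

\section{Notations and Definitions}

Logarithms are binary, and all input and output sets are finite. The inputs and outputs of $g$ are $(x,y)\in\cX\times\cY$ and $\pm1$. We write $\MI$ for mutual information and $X_{<k}$ for $(X_1,\ldots,X_{k-1})$, and similarly for other ranges.

All complexities refer to error $1/3$ on every valid input. Communication is counted in the worst case, public coins are free, and Bob alone may produce the output of $f\circ g^n$. Query costs are counted in expectation on the worst input. For Boolean functions, this changes $\Rdt$ by a constant factor only.

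\subsection{Protocols and information cost}

A protocol is a finite tree. Each internal node is a public coin toss or belongs to a player, who sends a symbol whose distribution depends on the node and on that player's input. The transcript $M$ includes the public coins. The \emph{length} is the maximum number of bits sent, with symbols written in binary. For $(X,Y)\sim\nu$, let
\[
  \IC_\nu(\tau)=\MI(X;M\mid Y)+\MI(Y;M\mid X).
\]
This is at most the length of $\tau$. Following~\cite{Bra15}, let $\IC(g)=\inf_\tau\max_\nu\IC_\nu(\tau)$. Here $\nu$ ranges over all distributions on $\cX\times\cY$, and $\tau$ ranges over protocols whose transcript determines an output that equals $g$ with probability at least $2/3$ on each input in its domain.

A \emph{predictor} at a player's node is a distribution on the next symbol that depends on the \emph{listener's} input. For a protocol with predictors, $\cost_\tau(x,y)$ is the expected sum, over the nodes visited on input $(x,y)$, of $\KL{p}{q}$, where $p$ is the speaker's distribution and $q$ is the predictor. By the chain rule,
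\begin{equation}\label{eqn_pred}
  \IC_\nu(\tau)\leq\E_\nu[\cost_\tau(X,Y)],
\end{equation}
with equality when the predictors are the listener's conditional distributions under $\nu$.

\begin{definition}[balanced pair]
Distributions $\mu_\pm$ on $g^{-1}(\pm1)$ form a \emph{balanced pair} if they have the same marginal on $\cY$. For a protocol $\tau$ on $\cX\times\cY$ and $\mu=(\mu_++\mu_-)/2$, define
\begin{equation}\label{eqn_delta}
  \Delta(\tau)=\E_\mu\bigl[\E[g\mid Y,M]^2\bigr]=\max_V\E_\mu\bigl[2gV-V^2\bigr],
\end{equation}
where $V$ ranges over $[-1,1]$-valued functions of $(Y,M)$.
\end{definition}

\subsection{Strategies}

Consider a finite tree in which some nodes belong to Alice. We call its nodes \emph{histories}. A \emph{strategy} assigns to each history $h$ the probability $A(h)$ that Alice produces her symbols in $h$ when the other symbols are as in $h$. Thus $A=1$ at the root, $A(h)=\sum_cA(hc)$ at her turns, and $A(hc)=A(h)$ at other turns.

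Any such function can be played by sending $c$ with probability $A(hc)/A(h)$. Any procedure with private coins and memory defines a strategy, and mixtures of strategies are strategies. An \emph{environment} is a strategy for all the remaining symbols. The probability of a history is the product of the two weights.

\section{Main Setup}

In this section, we derive the theorems from two lemmas. The first provides the hard distributions, and is proved in Section~\ref{sec_hard}.

\begin{lemma}\label{lem_hard}
There is a constant $c_1$ such that every $g$ with $I=\IC(g)\geq c_1$ has a balanced pair with the following property. For every protocol $\tau$ of length at most $2^{I/c_1}$ and each $b\in\{\pm1\}$,
\[
  \Delta(\tau)\leq c_1\left(\frac{\IC_{\mu_b}(\tau)}{I}+2^{-I/c_1}\right).
\]
\end{lemma}

The second is the simulation. It assumes nothing about the hardness of $g$, and is proved in Section~\ref{sec_induction}.

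\begin{lemma}\label{lem_induction}
Let $\mu_\pm$ be a balanced pair, let $K\geq9$ be odd, and let $\pi$ be a $C$-bit protocol on $\cX^n\times\cY^n$ with $C\geq2$. Put $\ell=(nCK)^3$. There is a noisy query algorithm that, given a $(1/K)$-hint for any $z$, samples Bob's view in $\pi$ under $\mu_z$ exactly. Moreover, for every $z$ there are protocols $\tau_1,\ldots,\tau_n$ on $\cX\times\cY$, of length at most $\ell$, such that with $S=\sum_k\Delta(\tau_k)$:
\begin{enumerate}[(i)]
\item on $z$, the expected cost is $O(S)$ and the expected number of queries is $O(K^2S)$;
\item $\sum_k\IC_{\mu_{z_k}}(\tau_k)\leq\IC_{\mu_z}(\pi)+4+O(K^2S\log\ell)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm_sim}]
Apply Lemma~\ref{lem_induction} to the pair from Lemma~\ref{lem_hard}. For large $c$, we have $\ell\leq2^{I/c_1}$ and $n2^{-I/c_1}=O(1/I)$. Summing Lemma~\ref{lem_hard} over the protocols $\tau_k$ with $b=z_k$ and using (ii), we get
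\[
  S\leq O(J/I)+O\left(\frac{K^2\log\ell}{I}\right)\cdot S.
\]
The coefficient of $S$ on the right is at most $1/2$ for large $c$. Hence $S=O(J/I)$, and (i) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm_comp} and~\ref{thm_lift}]
Let $I=\IC(g)$, and let $\pi$ solve $f\circ g^n$ with $C$ bits. Every input in the support of $\mu_z$ has $g^n(x,y)=z$. So an algorithm that samples Bob's view and returns his output solves $f$, with no larger error. Since both query measures are at most $n$, we may assume $C\leq nI$. If $C=0$, Bob's view does not depend on $z$ and no query is needed. If $C=1$, we regard $\pi$ as a $2$-bit protocol.

For Theorem~\ref{thm_lift}, fix an odd $K\geq\max\{9,1/\gamma\}$. A $\gamma$-hint can be degraded to a $(1/K)$-hint, and a noisy query can be answered by an exact one. The hypothesis of Theorem~\ref{thm_sim} holds when $I$ is at least a large constant times $\log n$. We obtain $\Rdt_\gamma(f)=O(C/I)$.

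For Theorem~\ref{thm_comp}, let $\Lambda=\log(nI)$, and let $c\geq1$ be the constant in Theorem~\ref{thm_sim}. If $I<162c\Lambda$, then $\nR(f)\cdot I\leq nI=O(n\Lambda)$ and there is nothing to prove. Otherwise, take the largest odd $K$ with $2cK^2\Lambda\leq I$. Then $9\leq K\leq I$ and $\log(nCK)\leq2\Lambda$, so Theorem~\ref{thm_sim} applies. Producing the hint by noisy queries costs $n/K^2=O(n\Lambda/I)$. Thus $\nR(f)=O((C+n\Lambda)/I)$.
\end{proof}

\section{Simulating a Strategy with Few Queries}

In this section, Alice must play one of two strategies according to a bit $b$ that she does not know. A query of bias $8/K$ is called \emph{weak}, and one of bias $1$ is called \emph{exact}.

\begin{lemma}\label{lem_lazy}
Let $K\geq9$ be odd and let $A_+,A_-$ be strategies on a finite tree. Put $\bar A=(A_++A_-)/2$ and $\beta(h)=(A_+(h)-A_-(h))/(2\bar A(h))$. There is a procedure for Alice that receives a hint $W$ with $\E W=b/K$ and makes at most $K^2+1$ weak or exact queries to $b$, all at her turns, with the following properties.

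Fix $b$ and an environment that sees neither the hint nor these queries. Let $M$ be the final history, and let $\widehat M$ be $M$ with the queries and answers inserted. Let $D$ be the expectation of $\beta^2$ at the final history when $\bar A$ plays against this environment. Then:
\begin{enumerate}[(a)]
\item $M$ is distributed as when $A_b$ plays against the environment;
\item the expected number of queries is at most $K^2D$, and their expected cost is at most $52D$;
\item $\MI(W;\widehat M)\leq6K^2D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta=2/K$ and $G=\{-1,-1+\delta,\ldots,1\}$. For $\beta\in[-1,1]$, let $r_\beta$ be the distribution with mean $\beta$ on two adjacent points of $G$. As $K$ is odd, $r_0$ is uniform on $\pm1/K$.

Alice keeps a state $s\in G$, starting at $s_0=W/K$. A \emph{move} from a state with $|s|<1$ goes to $s'=s\pm\delta$ with probability
\begin{equation}\label{eqn_move}
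  \frac12\cdot\frac{1+bs'}{1+bs}.
\end{equation}
All her other decisions depend only on the history, the state and private coins. In the \emph{reference process}, $W$ is uniform and each move is fair. The product of the factors~\eqref{eqn_move} telescopes, so an execution ending in state $s$ is $1+bs$ times as likely under $b$ as in the reference process. In particular, the reference process is the average of the processes for $b=\pm1$. Below, $\E$ and $\Pr$ refer to the reference process.

\paragraph{The invariant.}
We arrange that, in the reference process, Alice's weight for reaching history $h$ in state $s$ is $\bar A(h)r_{\beta(h)}(s)$. Under $b$, her weight for $h$ is then
\[
  \sum_s(1+bs)\bar A(h)r_{\beta(h)}(s)=\bar A(h)(1+b\beta(h))=A_b(h),
\]
which gives (a). The invariant holds at the root and is unaffected by the environment's turns.

At Alice's turn, let $p_c=\bar A(hc)/\bar A(h)$, ignoring symbols with $p_c=0$. Then $\sum_cp_c\beta(hc)=\beta(h)$. Her state has law $u=r_{\beta(h)}$, and we first move it to the law $v=\sum_cp_cr_{\beta(hc)}$. This is a Skorokhod embedding, which we build from potentials as in~\cite{CW76}. For $a\in1+\delta\mathbb{Z}$, let
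\[
  m(a)=\frac1\delta\Bigl(\sum_cp_c|\beta(hc)-a|-|\beta(h)-a|\Bigr)=\frac1\delta\sum_{s\in G}(v(s)-u(s))\,|s-a|.
\]
The two expressions agree because $|s-a|$ is linear in $s$ between adjacent grid points. By convexity $m\geq0$, and $m(a)=0$ for $|a|\geq1$. Taking second differences gives
\begin{equation}\label{eqn_flow}
  m(a)+v(a)=u(a)+\tfrac12m(a-\delta)+\tfrac12m(a+\delta).
\end{equation}

At state $a$, Alice makes a move with probability $m(a)/(m(a)+v(a))$ and otherwise stops, where $0/0=0$. The walk always stops at $\pm1$, so the linear equations for the expected numbers of visits to the states have a unique solution. By~\eqref{eqn_flow}, this solution is $m+v$. The walk therefore stops with law $v$. Having stopped at $s$, Alice sends $c$ with probability $p_cr_{\beta(hc)}(s)/v(s)$. This restores the invariant.

\paragraph{Number of moves.}
Let $N$ be the total number of moves and $s_*$ the final state. The state is a martingale with steps $\pm\delta$. Given $M$, the state $s_*$ has mean $\beta(M)$ and variance at most $\delta^2/4=1/K^2$. Hence
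\begin{equation}\label{eqn_moves}
  \delta^2\E N=\E(s_*-s_0)^2=\E s_*^2-1/K^2\leq D,\qquad\text{so}\qquad \E N\leq K^2D/4.
\end{equation}

\paragraph{Implementing the moves.}
The probability of moving up is $t_b=\frac12+\frac{b}{K(1+bs)}$. If $|s|\leq1/2$, then $|t_\pm-1/2|\leq2/K$. In this case Alice makes a weak query, gets an answer $a$, and moves up with probability
\[
  \frac{t_++t_-}{2}+a\cdot\frac{K(t_+-t_-)}{16}.
\]
This number lies in $[0,1]$ and has mean $t_b$. If a move is needed when $|s|>1/2$, or after $K^2$ weak queries, she makes an exact query instead. From then on she performs all moves without queries.

There are at most $N$ queries, and the weak ones have expected cost at most $(64/K^2)\E N\leq16D$. An exact query requires $N>K^2$ or a state with $|s-s_0|>1/3$. By~\eqref{eqn_moves} and the inequalities of Markov and Kolmogorov, this has probability at most $D/4+9D$. Fixing $b$ at most doubles these expectations, which proves (b).

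\paragraph{Information about the hint.}
Let $P_w$ be the law of $\widehat M$ under $b$ given $W=w$. Bounding the divergence of each $P_w$ from $(P_++P_-)/2$ by the $\chi^2$-divergence, we have
\[
  \MI(W;\widehat M)\leq\sum_h\frac{(P_+(h)-P_-(h))^2}{P_+(h)+P_-(h)}.
\]
There is no query exactly when $N=0$. Given $W$, nothing before the first move depends on $b$. So the terms with a query sum to at most $2\Pr[N\geq1]\leq2\E N$.

For $h$ without queries, $\Pr[W=w,N=0,M=h]=P_w(h)/2$. Let $V(h)=\frac{P_+(h)-P_-(h)}{P_+(h)+P_-(h)}$, with $0/0=0$, and write $V=V(M)$. Since $W=Ks_*$ when $N=0$, these terms sum to
\[
  2\E\bigl[(2Ks_*V-V^2)\mathbf 1_{N=0}\bigr].
\]
Without the indicator, the expectation equals $\E[2K\beta(M)V-V^2]\leq K^2D$. When $N\geq1$, we have $|Ks_*|\leq1+2N$, and so $|2Ks_*V-V^2|\leq7N$. The whole sum is thus at most $2K^2D+16\E N\leq6K^2D$. This proves (c).
\end{proof}

\section{Induction: Proof of Lemma~\ref{lem_induction}}\label{sec_induction}

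\subsection{The intermediate protocols}

We extend the tree of $\pi$ as follows. Before each of her bits, Alice may make queries. A query is a symbol naming a coordinate and a type, weak or exact, and it is followed by its answer. She may make at most $K^2+1$ queries to each coordinate. Bob ignores the queries and plays as in $\pi$. A history has at most $C+2n(K^2+1)$ symbols, each of at most $\lceil\log(2n+2)\rceil$ bits, so its length is at most $\ell$.

Let $R$ be the public coins of $\pi$, let $W$ be the hint, and put $P_k=(R,Y_{>k},W_{>k})$. For $k=n,\ldots,0$, we define a strategy $A^k$ for each value of $(X_{\leq k},P_k)$. It will query only coordinates larger than $k$.

Let $A^n$ be Alice's strategy in $\pi$. Given $A^k$, fix $(X_{<k},Y_k,P_k)$ and set
\[
  A_b=\E_{X_k\sim\mu_b(\cdot\mid Y_k)}\bigl[A^k_{X_{\leq k},P_k}\bigr]\qquad(b=\pm1).
\]
Let $A^{k-1}$ be the procedure of Lemma~\ref{lem_lazy} for $A_+,A_-$, using the hint $W_k$ and queries to $z_k$. The symbols of $A_\pm$ include the queries to larger coordinates, and their answers belong to the environment. None of these definitions depends on $z$.

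Now fix $z$. Sample $(X,Y)\sim\mu_z$, and independently sample $R$ and $W$. Let $M^k$ be the final history when Alice plays $A^k$ and queries are answered according to $z$. Lemma~\ref{lem_lazy}(a) gives the following:
\begin{quote}
$(\ast)$\quad Given $(X_{<k},Y,P_k)$, deleting from $M^{k-1}$ the queries to $z_k$ and their answers yields the law of $M^k$.
\end{quote}

Our algorithm samples $Y$ and $R$, which it can do without $z$ because the pair is balanced. It then plays $A^0$ against Bob, and outputs $Y$, $R$ and the bits of $\pi$ in $M^0$. By $(\ast)$, this is distributed exactly as Bob's view. Also by $(\ast)$, the number and types of its queries to $z_k$ are distributed as in $M^{k-1}$.

\subsection{The one-copy protocols}

The protocol $\tau_k$ has input $(X_k,Y_k)$, and $z_i$ is hardwired for all $i\neq k$. The players sample $(X_{<k},P_k)$ publicly, and Bob privately samples $Y_{<k}$ given $X_{<k}$. They then generate $M^k$, with Bob also supplying the answers to the queries. Its information cost under $\mu_{z_k}$ is
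\[
  J_k=\MI(X_k;M^k\mid X_{<k},Y_k,P_k)+\MI(Y_k;M^k\mid X_{\leq k},P_k).
\]

Run $\tau_k$ on $\mu_b$. The law of $(X_{<k},Y_k,P_k)$ does not depend on $b$. Given these variables, a history $h$ has probability $A_b(h)B(h)$, where $B$ does not depend on $b$. So for uniform $b$, the mean of $b$ given Bob's view is $\beta(h)$. It follows that $\Delta(\tau_k)$ is the average, over $(X_{<k},Y,P_k)$, of the quantity $D$ in Lemma~\ref{lem_lazy}. Summing part (b) of that lemma over $k$ proves (i).

\subsection{Decomposition of the information cost}

Define
\[
  \Phi_k=\MI(X_{\leq k};M^k\mid Y_{\leq k},P_k)+\MI(Y_{\leq k};M^k\mid X_{\leq k},P_k).
\]
Then $\Phi_n=\IC_{\mu_z}(\pi)$ and $\Phi_0=0$. Fix $k\geq1$, write $Z=(Y_k,P_k)$, and let
\[
  \Phi'=\MI(X_{<k};M^k\mid Y_{<k},Z)+\MI(Y_{<k};M^k\mid X_{<k},Z).
\]
By the chain rule,
\begin{align*}
  \Phi_k={}&\MI(X_{<k};M^k\mid Y_{<k},Z)+\MI(X_k;M^k\mid Y_{<k},X_{<k},Z)\\
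  &+\MI(Y_k;M^k\mid X_{\leq k},P_k)+\MI(Y_{<k};M^k\mid X_k,X_{<k},Z).
\end{align*}
The variables $X_k$ and $Y_{<k}$ are independent given $(X_{<k},Z)$. So we do not increase the sum by dropping $Y_{<k}$ from the condition of the second term and $X_k$ from that of the fourth. This gives
\begin{equation}\label{eqn_split}
  \Phi_k\geq J_k+\Phi'.
\end{equation}

It remains to compare $\Phi'$ with $\Phi_{k-1}$. Let $Q$ be the list of the positions, types and answers of the queries to $z_k$ in $M^{k-1}$. By $(\ast)$, we may identify $M^{k-1}$ with $(M^k,Q)$. Since $W_k$ is independent of $(X_{<k},Y_{<k},Z)$, the first term of $\Phi_{k-1}$ satisfies
\begin{align*}
  \MI(X_{<k};M^{k-1}\mid Y_{<k},Z,W_k)
  &\leq\MI(X_{<k};M^{k-1}\mid Y_{<k},Z)+\MI(W_k;M^{k-1}\mid X_{<k},Y_{<k},Z)\\
  &\leq\MI(X_{<k};M^{k}\mid Y_{<k},Z)+H(Q)+6K^2\Delta(\tau_k).
\end{align*}
The last step uses Lemma~\ref{lem_lazy}(c). The same bound holds for the second term, with $X_{<k}$ and $Y_{<k}$ exchanged.

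Each entry of $Q$ has at most $4\ell$ values. Give a list with $j$ entries the weight $(1-1/n)(4n\ell)^{-j}$. These weights sum to at most $1$, so by Lemma~\ref{lem_lazy}(b),
\[
  H(Q)\leq2/n+\E|Q|\cdot\log(4n\ell)\leq2/n+K^2\Delta(\tau_k)\log(4n\ell).
\]
Together with~\eqref{eqn_split}, we obtain
\[
  J_k\leq\Phi_k-\Phi_{k-1}+4/n+O(K^2\Delta(\tau_k)\log\ell).
\]
Summing over $k$ proves (ii), and completes the proof of Lemma~\ref{lem_induction}.\qed

\section{Hard Distributions: Proof of Lemma~\ref{lem_hard}}\label{sec_hard}

In this section, $T$ and $\ell\geq2$ are parameters to be fixed later.

\begin{definition}[metered protocol]
A \emph{metered protocol} is a protocol with predictors in which some transcripts are marked as aborted, and
\[
  \cost(x,y)\leq T\cdot\Pr[\ab\mid x,y]+1/\ell\qquad\text{for all }(x,y)\in\cX\times\cY.
\]
\end{definition}

\subsection{An odometer}

The check in the next proof is a discrete variant of the one in~\cite{BW15}.

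\begin{lemma}\label{lem_odo}
There is a constant $c_0$ such that the following holds when $T\geq c_0\log\ell$. For every protocol $\tau$ of length at most $\ell$ and every distribution $\nu$, there is a metered protocol $\tau'$ such that:
\begin{enumerate}[(i)]
\item $\Pr_\nu[\ab]\leq c_0(\IC_\nu(\tau)+1/\ell)/T$;
\item on every input, the protocols can be coupled so that the transcript of $\tau$ is a fixed function of that of $\tau'$, except with probability $\Pr[\ab\mid x,y]+1/\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write the symbols of $\tau$ in binary, and give it the predictors that achieve equality in~\eqref{eqn_pred}.

\paragraph{Smoothing.}
Instead of sending a bit, the speaker samples it privately and sends $\kappa=O(\log\ell)$ copies, each flipped independently with probability $1/3$. Both players continue with the majority. Choose $\kappa$ odd and large enough that the majority is wrong with probability at most $\ell^{-4}$. The decoded transcript is then within statistical distance $\ell^{-3}$ of that of $\tau$, on every input.

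The listener predicts a block by applying the same noise to a bit drawn from the old predictor. For each bit of the new protocol, the speaker's conditional probability $p$ and the predicted conditional probability $q$ lie in $[1/3,2/3]$. A block costs at most $\kappa$, and by data processing it costs no more than the bit that it replaces. Hence the expected cost under $\nu$ is at most
\[
  \IC_\nu(\tau)+\ell^{-3}\cdot\ell\kappa=\IC_\nu(\tau)+O(1/\ell).
\]

\paragraph{The check.}
Let $L=\Theta(\ell^2)$ be an integer with a large implied constant, and let $t(j)=\max\{L-|j|,0\}/L^2$, a distribution on the integers. Before each bit of the smoothed protocol, with public probability $\lambda=56/T$, the players do the following.
\begin{enumerate}
\item The speaker computes $a=\lfloor Lp\rfloor$ and sends $j$ with probability $P(j)=t(j-a)$.
\item The listener computes $a'=\lfloor Lq\rfloor$ and $Q(j)=t(j-a')$, and announces whether $Q(j)=0$. If so, the protocol aborts.
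\end{enumerate}
This defines $\tau'$. A check that does not abort has no effect on the run, so (ii) holds.

With $d=|a-a'|$, a check aborts with probability $\alpha=d(d+1)/(2L^2)$. We have $|d-L|p-q||<1$, and $2(p-q)^2\leq\KL pq\leq7(p-q)^2$ on $[1/3,2/3]$. Therefore
\begin{equation}\label{eqn_alpha}
  \KL pq\leq28\alpha+14/L^2\qquad\text{and}\qquad\alpha\leq\KL pq+2/L^2.
\end{equation}
The probability of aborting at a node that is reached is $\lambda\alpha$. Summing the second inequality over the at most $\ell\kappa$ bits of a run gives (i).

\paragraph{The cost of a check.}
The listener predicts $j$ by $Q$, mixed with weight $L^{-2}$ of the uniform distribution on $\{-L,\ldots,2L\}$. The values with $Q(j)=0$ contribute $O(\alpha\log L)$ to the divergence. For the other values, use
\[
  P\ln(P/Q)\leq(P-Q)+(P-Q)^2/Q.
\]
Over the support of $Q$, we have $\sum(P-Q)\leq0$, $|P-Q|\leq d/L^2$, and $\sum1/Q=O(L^2\log L)$. So these values contribute $O(\alpha\log L+L^{-2})$, including the effect of the mixing. The speaker predicts that the listener aborts with probability $L^{-2}$, which again costs $O(\alpha\log L+L^{-2})$.

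By~\eqref{eqn_alpha}, a possible check and the following bit together cost at most
\[
  28\alpha+\lambda\alpha\cdot O(\log L)+O(L^{-2})\leq T\lambda\alpha+O(L^{-2}),
\]
where we used $T\lambda=56$ and $T\geq c_0\log\ell$. Summing over a run gives $T\Pr[\ab\mid x,y]+O(\ell\kappa/L^2)$. By the choice of $L$, the protocol is metered.
\end{proof}

\subsection{The minimax argument}

From now on, let $\ell=2^{T/c_0}$, with $T\geq c_0$.

\begin{lemma}\label{lem_minimax}
There is a constant $c_2$ such that, if $\IC(g)>c_2T$, then $g$ has a balanced pair for which every metered protocol $\tau'$ satisfies
\[
  \Delta(\tau')\leq\tfrac12\Pr_\mu[\ab]+1/\ell.
\]
\end{lemma}

\begin{proof}
Take a metered protocol, a $[-1,1]$-valued function $V$ of Bob's view, and a function $\phi:\cY\to\mathbb R$. On the domain of $g$, define
\[
  F(x,y)=g(x,y)\bigl(2\E[V\mid x,y]+\phi(y)\bigr)-\E[V^2\mid x,y]-\tfrac12\Pr[\ab\mid x,y].
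\]
The set $\cF$ of all such functions is convex, since we can mix protocols using public coins and average the functions $\phi$.

Suppose first that no $F\in\cF$ exceeds $1/\ell$ everywhere. By the separating hyperplane theorem, some distribution $\mu$ on the domain has $\E_\mu F\leq1/\ell$ for all $F\in\cF$. As $\phi$ is arbitrary, $\E_\mu[g\mid Y]=0$. Hence $\mu$ is the average of a balanced pair, and the claimed inequality follows from~\eqref{eqn_delta}.

Suppose instead that some $F\in\cF$ exceeds $1/\ell$ everywhere. We show that $\IC(g)=O(T)$, which is a contradiction for large $c_2$. The players repeat the corresponding protocol independently, and Bob keeps the sum $S_j=\sum_{i\leq j}(2V_i+\phi(y))$. After run $j$, he announces the sign of $S_j$ if $|S_j|\geq50$, and this is the output. Otherwise he says ``continue.'' The players give up after $\lceil100\ell\rceil$ runs, or once $1300$ runs have aborted.

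\paragraph{Correctness.}
Fix an input in the domain, and let $a=g\cdot(2\E V+\phi(y))$. Then $a$ is larger than each of $1/\ell$, $\E V^2$ and $\Pr[\ab]/2$. Consider the first $j^*=\lceil100/a\rceil\leq\lceil100\ell\rceil$ runs of an infinite sequence of runs. The sum $gS_j$ has mean $ja$, and $S_{j^*}$ has variance at most $4j^*\E V^2\leq404$. By Kolmogorov's inequality, except with probability $404/2500<1/6$, we have $|gS_j-ja|<50$ for all $j\leq j^*$. In that case, the sum crosses the correct threshold first, and does so by time $j^*$.

The expected number of aborts among these runs is at most $201$. It reaches $1300$ with probability less than $1/6$. The error is thus below $1/3$.

\paragraph{Cost.}
Fix any input in $\cX\times\cY$, and use the given predictors within each run. Whether a run starts is determined by the earlier runs. So the expected total cost of the runs is at most
\[
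  T\cdot\E[\text{number of aborts}]+\lceil100\ell\rceil/\ell\leq1300T+101.
\]
Between runs, Alice predicts each sign with probability $1/(4\ell)$. These messages cost at most $\lceil100\ell\rceil/\ell+\log(4\ell)=O(T)$ in total. By~\eqref{eqn_pred}, the information cost is $O(T)$ under every distribution.
\end{proof}

\subsection{Putting together}

\begin{proof}[Proof of Lemma~\ref{lem_hard}]
Let $T=I/(2c_2)$, which is at least $c_0$ when $c_1$ is large, and take the pair from Lemma~\ref{lem_minimax}. Let $\tau$ have length at most $\ell$, and fix $b$. Apply Lemma~\ref{lem_odo} with $\nu=\mu_b$ to obtain $\tau'$. Let $a$ and $a_b$ be its abort probabilities under $\mu$ and $\mu_b$, and let $\beta=\E_\mu[g\mid Y,M]$ in $\tau'$.

Aborting is determined by Bob's view, and $1+b\beta\geq(1-\beta^2)/2$. Thus
\[
  a_b=\E_\mu\bigl[(1+b\beta)\mathbf 1_{\ab}\bigr]\geq\bigl(a-\Delta(\tau')\bigr)/2.
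\]
Combining this with $\Delta(\tau')\leq a/2+1/\ell$ gives
\[
  a\leq4a_b+2/\ell\qquad\text{and}\qquad\Delta(\tau')\leq2a_b+2/\ell.
\]

Evaluate the optimal function $V$ for $\tau$ on the transcript decoded from $\tau'$. The score $2gV-V^2$ lies in $[-3,1]$, so~\eqref{eqn_delta} and Lemma~\ref{lem_odo}(ii) imply
\[
  \Delta(\tau)\leq\Delta(\tau')+4(a+1/\ell)\leq18a_b+14/\ell.
\]
By Lemma~\ref{lem_odo}(i), this is $O(\IC_{\mu_b}(\tau)/I+1/\ell)$. Since $\ell=2^{I/(2c_0c_2)}$, the lemma holds for a large enough $c_1$.
\end{proof}

\begin{thebibliography}{CFKMP21}
\small
\bibitem[ABK21]{ABK21} A.~Anshu, S.~Ben-David, and S.~Kundu. On query-to-communication lifting for adversary bounds. In \emph{CCC}, 2021.
\bibitem[BB20a]{BB20a} S.~Ben-David and E.~Blais. A tight composition theorem for the randomized query complexity of partial functions. In \emph{FOCS}, 2020.
\bibitem[BB20b]{BB20b} S.~Ben-David and E.~Blais. A new minimax theorem for randomized algorithms. In \emph{FOCS}, 2020.
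\bibitem[BBCR13]{BBCR13} B.~Barak, M.~Braverman, X.~Chen, and A.~Rao. How to compress interactive communication. \emph{SIAM J. Comput.}, 42(3), 2013.
\bibitem[BBGM22]{BBGM22} S.~Ben-David, E.~Blais, M.~G\"o\"os, and G.~Maystre. Randomised composition and small-bias minimax. In \emph{FOCS}, 2022.
\bibitem[Bra15]{Bra15} M.~Braverman. Interactive information complexity. \emph{SIAM J. Comput.}, 44(6), 2015.
\bibitem[BW15]{BW15} M.~Braverman and O.~Weinstein. An interactive information odometer and applications. In \emph{STOC}, 2015.
\bibitem[CFKMP21]{CFKMP21} A.~Chattopadhyay, Y.~Filmus, S.~Koroth, O.~Meir, and T.~Pitassi. Query-to-communication lifting using low-discrepancy gadgets. \emph{SIAM J. Comput.}, 50(1), 2021.
\bibitem[CW76]{CW76} R.~V. Chacon and J.~B. Walsh. One-dimensional potential embedding. In \emph{S\'eminaire de Probabilit\'es X}, 1976.
\bibitem[GJPW18]{GJPW18} M.~G\"o\"os, T.~S. Jayram, T.~Pitassi, and T.~Watson. Randomized communication versus partition number. \emph{ACM Trans. Comput. Theory}, 10(1), 2018.
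\bibitem[GLSS19]{GLSS19} D.~Gavinsky, T.~Lee, M.~Santha, and S.~Sanyal. A composition theorem for randomized query complexity via max-conflict complexity. In \emph{ICALP}, 2019.
\bibitem[GPW20]{GPW20} M.~G\"o\"os, T.~Pitassi, and T.~Watson. Query-to-communication lifting for BPP. \emph{SIAM J. Comput.}, 49(4), 2020.
\bibitem[IR24]{IR24} S.~Iyer and A.~Rao. XOR lemmas for communication via marginal information. In \emph{STOC}, 2024.
\bibitem[Iye25]{Iye25} S.~Iyer. Lifting for arbitrary gadgets. arXiv:2503.24351, 2025.
\bibitem[KLLRX15]{KLLRX15} I.~Kerenidis, S.~Laplante, V.~Lerays, J.~Roland, and D.~Xiao. Lower bounds on information complexity via zero-communication protocols and applications. \emph{SIAM J. Comput.}, 44(5), 2015.
\bibitem[MM24]{MM24} Y.~Manor and O.~Meir. Lifting with inner functions of polynomial discrepancy. arXiv:2404.07606, 2024.
\bibitem[PP26]{PP26} S.~Pednekar and S.~Podder. Composition theorem for randomized query complexity. arXiv:2611.08574, 2026.
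\bibitem[Saw26]{Saw26} P.~Sawettamalya. Weak composition theorems for randomized communication. arXiv:2611.16192, 2026.
\bibitem[She26]{She26} A.~A. Sherstov. Optimal XOR lemmas for information complexity. arXiv:2611.30432, 2026.
\bibitem[SY25]{SY25} P.~Sawettamalya and H.~Yu. Strong XOR lemma for information complexity. In \emph{STOC}, 2025.
\bibitem[SY26]{SY26} P.~Sawettamalya and H.~Yu. Gap-majority lemmas in communication complexity. arXiv:2607.07396, 2026.
\bibitem[Yu22]{Yu22} H.~Yu. Strong XOR lemma for communication with bounded rounds. In \emph{FOCS}, 2022.
\end{thebibliography}

\appendix

\section{Theorem~\ref{thm_lift} Implies Corollary~\ref{cor}}\label{app_cor}

A $\gamma$-hint can be produced by revealing each bit with probability $\gamma$ and using a random bit otherwise. Hence $\Rdt_\gamma(f)\geq\Rdt(f)-\gamma n$. Taking a small constant $\gamma$ proves (a).

For (b), let $\gamma=1/6$, and let $z$ have $s$ sensitive coordinates. An algorithm making $q$ expected queries on $z$ reads one of them, say $i$, with probability at most $q/s$. Flipping $z_i$ changes the law of the hint by $\gamma$ in statistical distance. It therefore changes the law of the output by at most $\gamma+q/s$. This must be at least $1/3$, so $\Rdt_\gamma(f)\geq s/6$.

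For (c), let $f'$ be the relation on $nt$ bits that applies $f$ to the parities of $n$ blocks of size $t$. Then $f\circ(g^{\oplus t})^n=f'\circ g^{nt}$. Let $\gamma=1/16$, and suppose that $f'$ can be solved from a $\gamma$-hint with $q$ expected queries. To solve $f$ on $z$, run this algorithm on a uniformly random string whose block parities are $z$, producing the hint by revealing bits as above.

Any $t-1$ bits of a block are uniform, so we need to query $z_i$ only when the last unrevealed bit of block $i$ is needed. This requires either that the hint reveals at least $t/2$ bits of the block, or that the algorithm queries at least $t/2$ of them. The former has probability at most $2^t\gamma^{t/2}=2^{-t}$. Thus
\[
  \Rdt(f)\leq2q/t+n2^{-t}\leq2q/t+1/2.
\]
Since $\Rdt(f)\geq1$, we get $\Rdt_\gamma(f')\geq t\cdot\Rdt(f)/4$. Applying Theorem~\ref{thm_lift} to $f'$ proves (c).

\end{document}
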